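# Single commutators in simple C\*-algebras with strict comparison

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $A$ be a simple, unital, infinite-dimensional C\*-algebra with strict comparison by traces. We prove that every $a\in A$ annihilated by all tracial states is a single commutator $a=xy-yx$, with $\|x\|\,\|y\|\le K\|a\|$ for an absolute constant $K$. We assume neither nuclearity nor the existence of projections, and the trace simplex is arbitrary. In particular, this determines the commutators in the Jiang–Su algebra and in the reduced C\*-algebras of free groups.

## 1. Introduction

Let $T(A)$ be the set of tracial states of a unital C\*-algebra $A$. Call $a\in A$ *trace-zero* if $\tau(a)=0$ for all $\tau\in T(A)$. The trace-zero elements form the closed linear span of the commutators $[x,y]=xy-yx$. The basic problem, solved by Shoda for matrices and by Brown and Pearcy for $B(H)$, is to decide which elements are themselves commutators. The best previous results are the following.

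* Building on work of Fack, Thomsen and Marcoux [Ma], Kaftal, Ng and Zhang [KNZ] wrote every trace-zero element as a sum of **two** commutators. Their algebras are simple, separable and unital, with real rank zero, stable rank one and strict comparison of projections.
* Ng and Robert [NR] removed the need for projections. In pure C\*-algebras whose quasitraces are traces they obtained **seven** commutators, and **three** in the unital case.
* Wen, Fang and Yao [WFY] obtained one commutator in II$_1$ factors. Cui and Ma [CM] obtained one commutator for the algebras of [KNZ] and for further simple algebras of **real rank zero**, without a norm bound. They single out the Jiang–Su algebra $\mathcal Z$ and the reduced free group C\*-algebras as open cases.
* Burgstaller [Bu] obtained one commutator for self-adjoint trace-zero elements of $\mathcal Z$, and hence two for general ones. Ravnanger [Ra] showed that commutators are dense among the trace-zero elements of a selfless tracial C\*-algebra, such as $C_r^*(\mathbb F_n)$.
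* A single commutator with an absolute norm bound is known for matrices, by Shen, Wang and Zhi [SWZ] and Tran [Tr], answering a question of [JOS]. Wang [Wa] obtained this for finite von Neumann algebras.

For positive $b$ put $d_\tau(b)=\lim_n\tau(b^{1/n})$, and let $\precsim$ denote Cuntz subequivalence. A simple unital $A$ has *strict comparison by traces* if $T(A)\neq\emptyset$ and, for $b,c\in(A\otimes\mathcal K)_+$,
$$d_\tau(b)<d_\tau(c)\ \text{ for all }\tau\in T(A)\quad\Longrightarrow\quad b\precsim c .$$

**Theorem A.** *There is an absolute constant $K$ with the following property. Let $A$ be a simple, unital, infinite-dimensional C\*-algebra with strict comparison by traces. For every trace-zero $a\in A$ there are $x,y\in A$ with*
$$a=[x,y],\qquad \|x\|\,\|y\|\le K\|a\| .$$

**Corollary B.**

1. *In $\mathcal Z$, in $C_r^*(\mathbb F_n)$ for $n\ge2$, and in $C^*_r(\Gamma)$ for every C\*-simple linear group $\Gamma$, the commutators are exactly the elements of trace zero.*
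2. *In a simple, unital, exact, $\mathcal Z$-stable C\*-algebra, an element is a commutator if and only if it is trace-zero and is not a nonzero scalar. This covers all unital classifiable C\*-algebras.*

*Proof.* The algebras in (1) have strict comparison by traces [Rø2, AGKP, Vi]. An algebra as in (2) either has strict comparison by traces or is purely infinite [Rø2]. The purely infinite case is [CM, Theorem 1.2]. ∎

Some regularity hypothesis is necessary. There are simple, unital, nuclear, monotracial algebras containing trace-zero elements that are not finite sums of commutators [Ro]. To my knowledge, the norm bound in Theorem A is new even for UHF algebras.

**Method.** The usual approach cuts $a$ into blocks by projections and solves Sylvester equations between the blocks. Without projections, any cut leaves an error along its boundary. We deal with this in two stages.

In Sections 3 and 4 we solve the equation with uniform bounds, up to an error of small *rank*. We first solve it in the tracial ultrapower, arranging that one factor has a cyclic generator of small rank. Cyclicity then turns the small-norm part of the lifting error into an error of small rank.

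In Sections 5 and 6 we find an exact, non-self-adjoint local normal form for $a$. It allows two similarities to move the error into the interior of three blocks without disturbing their boundaries. There the error is absorbed.

Several ingredients are borrowed. The dichotomy between large and small mass follows [SWZ, Wa], and the planar lattice of spectra follows [JOS]. The two square-zero similarities are a version of Fillmore's method of prescribing the diagonal of a matrix; compare [CM, Lemma 2.1]. The reduction from seven commutators to two is Marcoux's [Ma].

## 2. Preliminaries

From now on $A$ is as in Theorem A, and $\operatorname{her}(b)=\overline{bAb}$.

We may assume that $A$ is separable. Indeed, a separable elementary subalgebra containing $a$ is simple, is infinite-dimensional and has strict comparison by traces [FHL, §8.2]. The element $a$ lies in the closed span of the commutators of this subalgebra.

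We use the following results.

* **(A1)** Lower semicontinuous 2-quasitraces on $A$ are traces [NR, §3]. The algebra $A$ is pure [Th2], and therefore has stable rank one [Li]. These properties pass to nonzero hereditary subalgebras, which are stably isomorphic to $A$.
* **(A2)** Every strictly positive $f\in\operatorname{Aff}T(A)$ has the form $f(\tau)=d_\tau(c)$ with $c\in(A\otimes\mathcal K)_+$ [Th1, Theorem 8.11].
* **(A3)** Suppose $b\precsim c$ in an algebra of stable rank one. Then $b=y^*y$ for some $y$ with $yy^*\in\operatorname{her}(c)$ [CEI]. Also, for each $\varepsilon>0$ there are $\eta>0$ and a unitary $u$ in the unitization with $u(b-\varepsilon)_+u^*\in\operatorname{her}((c-\eta)_+)$ [Rø1, Proposition 2.4].
* **(A4)** Let $D\subseteq A$ be hereditary and let $d\in D$ be trace-zero in $A$. Then $d=\sum_{j=1}^7[x_j,y_j]$ with $x_j,y_j\in D$, and $\|x_j\|\|y_j\|$ is at most an absolute constant times $\|d\|$. This is [NR, Theorem 1.1], which applies because bounded traces on $D$ extend to $A$.

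The recent preprint [Th2] is used only in (A1). It is not needed if $A$ is already known to be pure or to have stable rank one (see [Th1]). This is so in every application of Theorem A in Corollary B.

Tracial states on $A$ are faithful. Since $T(A)$ is a Choquet simplex, $\operatorname{Aff}T(A)$ has Riesz interpolation.

By (A2) and (A3), if $f\in\operatorname{Aff}T(A)$ and $0<f(\tau)<d_\tau(b)$ for all $\tau$, then some $c\in\operatorname{her}(b)_+$ has $d_\tau(c)=f(\tau)$. Put $c_\eta=\min(c/\eta,1)$. By Dini's theorem, as $\eta\to0$,
$$\tau(c_\eta)\to f(\tau),\qquad 0\le\tau(c_\eta-c_\eta^2)\le f(\tau)-\tau(c_\eta)\to0,\qquad\text{uniformly in }\tau. \tag{2.1}$$

### The tracial ultrapower

Fix a free ultrafilter $\omega$ on $\mathbb N$. Put $\|x\|_2=\sup_{\tau\in T(A)}\tau(x^*x)^{1/2}$ and
$$J=\{(x_n)\in\ell^\infty(A):\lim_\omega\|x_n\|_2=0\},\qquad M=\ell^\infty(A)/J .$$
Each $\tau=(\tau_n)\in\mathcal T:=T(A)^{\mathbb N}$ defines a trace $\tau(x)=\lim_\omega\tau_n(x_n)$ on $M$. These traces form a faithful family, and they define $\|\cdot\|_2$ on $M$. Statements about traces on $M$ always refer to all $\tau\in\mathcal T$. We write $\hat x(\tau)=\tau(x)$.

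Let $G$ be the space of functions $(\tau_n)\mapsto\lim_\omega f_n(\tau_n)$ on $\mathcal T$, where $(f_n)$ is bounded in $\operatorname{Aff}T(A)$. An inequality in $G$ holds for representing sequences up to constants $\varepsilon_n\to_\omega0$. Hence $G$ has Riesz interpolation, and so Riesz decomposition.

By *saturation* we mean the following case of Kirchberg's $\varepsilon$-test [KR, Lemma 3.1]. Consider finitely many unknowns in prescribed norm balls of $M$. Impose finitely many conditions of the form $P=0$ or $\operatorname{Re}\hat P\le0$, where $P$ is a \*-polynomial with coefficients in $M$. If the conditions can be met with arbitrarily small error, in $\|\cdot\|_2$ and uniformly on $\mathcal T$ respectively, then they can be met exactly.

The next lemma is essentially known (compare [FL]), and we include a proof.

**Lemma 2.1.**

(a) *If $p,q\in M$ are projections and $f\in G$ satisfies $0\le f\le\hat p,\hat q$, then $p$ and $q$ have equivalent subprojections with trace function $f$. In particular, $\hat p=\hat q$ implies $p\sim q$.*

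(b) *$M$ and its corners have real rank zero and stable rank one.*

*Proof.* (a) Lift $p$ to positive contractions $p_n$ and put $b_n=(2p_n-1)_+$. Both $(b_n)$ and its local unit $(\min(2p_n,1))$ lift $p$. Define $b_n'$ from $q$ in the same way. By interpolation, $f$ has a representing sequence with $0\le f_n(\tau)\le\tau(b_n),\tau(b'_n)$.

If $b_n$ or $b_n'$ is zero, put $y_n=0$. Otherwise perturb $f_n$ by at most $1/n$ to make these inequalities strict. By (2.1) and (A3) there is a contraction $y_n$ with
$$y_n^*y_n\in\operatorname{her}(b_n),\qquad y_ny_n^*\in\operatorname{her}(b_n'),\qquad d_\tau(y_n^*y_n)=f_n(\tau)\le\tau(y_n^*y_n)+1/n .$$
Then $y=(y_n)$ is a partial isometry in $qMp$ with $\tau(y^*y)=f(\tau)$.

(b) Every $x\in A$ is a limit of elements $u(|x|+\varepsilon)$ with $u$ unitary and $\varepsilon\to0$. Hence $\ell^\infty(A)$ has stable rank one, and this passes to quotients and corners.

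Let $h\in A$ be self-adjoint and $\varepsilon>0$. We claim that there are positive contractions $e\in\operatorname{her}(h_+)$ acting as a unit on $(h-2\varepsilon)_+$, with $\|e-e^2\|_2$ arbitrarily small. Put $k=\min(h_+/\varepsilon,1)$. If the spectrum of $h$ misses $(0,\varepsilon)$, take $e=k$. Otherwise
$$d_\tau((h-\varepsilon)_+)<\tau(k)<d_\tau(h_+)\quad\text{for all }\tau .$$
Choose $c\in\operatorname{her}(h_+)_+$ with $d_\tau(c)=\tau(k)$. Apply (A3) to $(h-\varepsilon)_+\precsim c$ in $\operatorname{her}(h_+)$, and take $e=u^*c_\eta u$ with $\eta$ small. This proves the claim.

For self-adjoint $h\in M$, the claim applied to a lift gives a projection $e$ with $eh_-=0$ and $e(h-2\varepsilon)_+=(h-2\varepsilon)_+$. Then $(h-2\varepsilon)_+-h_-+\varepsilon(2e-1)$ is self-adjoint, invertible and within $3\varepsilon$ of $h$. So $M$, and hence every corner, has real rank zero. ∎

By (a), a projection $p$ can be partitioned according to any finite decomposition of $\hat p$ in $G_+$. A partition into $n$ parts of equal trace extends to a system of matrix units.

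**Lemma 2.2.** *Let $p\in M$ be a projection and let $y,x_1,\dots,x_m\in pMp$ be self-adjoint.*

(a) *For every $k$ there is a partition $p=q_1+\dots+q_k$ with $\tau(q_lx_i)=\tau(x_i)/k$ for all $l,i$.*

*Assume now that $\hat x_i\le0$ for all $i$.*

(b) *For every $\varepsilon>0$ there are a finite partition $p=\sum_{s,j}p_{sj}$, real numbers $|\lambda_j|\le\|y\|$ and probability vectors $(\theta_{sj})_j$ such that, with $p_s=\sum_jp_{sj}$,*
$$\Big\|y-\sum_{s,j}\lambda_jp_{sj}\Big\|\le\varepsilon,\qquad \hat p_{sj}=\theta_{sj}\hat p_s,\qquad \tau(p_sx_i)\le2\varepsilon\tau(p_s).$$

(c) *For every $\kappa>0$ there is a partition $p=p'+p''$ commuting with $y$ such that*
$$\tau(p'x_i)\le0,\quad \tau(p''x_i)\le0,\quad \tau(p'y^2)\ge\kappa\tau(p'),\quad \tau(p''y^2)\le\kappa\tau(p'').$$

*Proof.* Approximate $y$ by a self-adjoint element of finite spectrum. Then successively do the same for the compressions of $x_1,\dots,x_m$ to the spectral projections obtained so far. This gives a partition $p=\sum_je_j$ and real numbers $\lambda_j,\mu_{ij}$ with
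$$\Big\|y-\sum_j\lambda_je_j\Big\|\le\varepsilon,\qquad\|e_jx_ie_j-\mu_{ij}e_j\|\le\varepsilon .$$

For (a), divide each $e_j$ into $k$ parts of equal trace, collect one part from each $e_j$ into $q_l$, and use saturation.

For (b), note that $\sum_j(\mu_{ij}-\varepsilon)\hat e_j\le0$ for each $i$. We claim that $\hat e_j=\sum_s\theta_{sj}g_s$, where $g_s\in G_+$ and each probability vector $\theta_s$ satisfies the same $m$ linear inequalities.

Start with the standard basis vectors and impose the inequalities one at a time. Let $c_s$ be the value at $\theta_s$ of the next linear form, so that
$$\sum_{c_s>0}c_sg_s\le\sum_{c_t<0}|c_t|g_t .$$
Riesz decomposition gives $h_{st}\in G_+$ with $\sum_th_{st}=c_sg_s$ and $\sum_sh_{st}\le|c_t|g_t$. Use the vectors $\theta_s/c_s+\theta_t/|c_t|$ with coefficients $h_{st}$, together with the vectors $\theta_t$ for which $c_t\le0$, with their remaining coefficients. These vectors satisfy the new inequality and all earlier ones. Normalizing them proves the claim.

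Now partition $e_j=\sum_sp_{sj}$ with $\hat p_{sj}=\theta_{sj}g_s$. Then $\hat p_s=g_s$ and
$$\tau(p_sx_i)\le\sum_j(\mu_{ij}+\varepsilon)\theta_{sj}\,\tau(p_s)\le2\varepsilon\tau(p_s).$$

For (c), let $p'$ be the sum of those $p_s$ for which $\sum_j\theta_{sj}\lambda_j^2\ge\kappa$. All the required conditions hold with errors tending to $0$ with $\varepsilon$, so saturation applies. ∎

## 3. Commutators in the tracial ultrapower

Fix $0<r\le1$. Call $B\in pMp$ *$r$-cyclic* if there are a projection $v\in M$ with $\hat v\le r$, an element $W\in vMp$, and $R_0,\dots,R_N\in M$ such that
$$\sum_{j=0}^NR_jWB^j=p. \tag{3.1}$$
It suffices that $p$ lie in the closed left ideal generated by the $WB^j$, since elements of $pMp$ near $p$ are invertible there. The property is preserved by similarities in $pMp$ and by $B\mapsto\lambda p+\mu B$ with $\mu\ne0$. It is automatic if $\hat p\le r$.

A *$K$-representation* of $x\in pMp$ is an identity $x=[B,C]$ in $pMp$ with $\|B\|\le1$, $\|C\|\le K$ and $B$ $r$-cyclic.

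**Theorem 3.1.** *There is an absolute constant $K_0$, independent of $r$, such that every trace-zero contraction in every corner $pMp$ has a $K_0$-representation.*

We need four lemmas.

**Lemma 3.2.** *Let $p=p_1+\dots+p_N$ with $N\le n^2$, and let $x\in pMp$. If each $p_ixp_i$ has a $K$-representation in $p_iMp_i$, then $x$ has a $K'$-representation, where*
$$K'=5n\big(K+N^2\max_{i\ne j}\|p_ixp_j\|\big).$$
*The same holds with cyclicity omitted from both hypothesis and conclusion.*

*Proof.* Write $p_ixp_i=[B_i,C_i]$. Choose distinct $\lambda_i\in\mathbb C$ with real and imaginary parts in $\{0,3,\dots,3(n-1)\}$. Put $B=\sum_i(\lambda_ip_i+B_i)$, so that $\|B\|\le5n$.

For $i\ne j$, the map $[B,\cdot\,]$ on $p_iMp_j$ is within $2$ of the scalar $\lambda_i-\lambda_j$. It therefore has an inverse of norm at most $1$. Solve $[B,C_{ij}]=p_ixp_j$. Then $x=[B,\sum_iC_i+\sum_{i\ne j}C_{ij}]$, and rescaling gives the bound.

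For cyclicity, Lemma 2.1 lets us take all the witnesses $W_i$ in $vMp_i$, for one projection $v$ with $\hat v=r$. Put $W=\sum_iW_i$. By Runge's theorem, each $p_i$ is a norm limit of polynomials in $B$. Thus the closed left ideal generated by the $WB^j$ contains all $W_iB_i^j$, and hence contains $p$. ∎

**Lemma 3.3.** *A self-adjoint trace-zero contraction $y\in pMp$ has a $2$-representation.*

*Proof.* Fix an integer $m\ge1/r$. We find a unitary $u$, a projection $v$ and an element $C$ in $pMp$ with
$$y=[u,C],\qquad\|C\|\le2,\qquad\sum_{j=0}^{m-1}u^{-j}vu^j=p .$$
The last identity shows that $u$ is $r$-cyclic. By saturation, the first identity need only hold approximately.

Apply Lemma 2.2(b) with $x_1=y$ and $x_2=-y$. For $p_s\ne0$ we get $|\sum_j\theta_{sj}\lambda_j|\le3\varepsilon$. Let $n$ be a large multiple of $m$. Divide $p_s$ into $n$ projections of equal trace, choosing $\lfloor n\theta_{sj}\rfloor$ of them under $p_{sj}$. They form the diagonal of a unital copy of $M_n$ in $p_sMp_s$.

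Take the diagonal matrix with value $\lambda_j$ on the projections chosen under $p_{sj}$ and $0$ on the rest, and subtract its mean. This gives a traceless real diagonal matrix $y_s$ with $\|y_s\|\le2$. For large $n$ we have $\|y-\sum_sy_s\|_2\le5\varepsilon$.

Order the entries of $y_s$ so that all partial sums lie in $[-2,2]$. Let $c_s$ be the diagonal matrix of partial sums and $u_s$ the cyclic shift. Then
$$y_s=c_s-u_sc_su_s^*=[u_s,-c_su_s^*].$$
Let $v_s$ be the sum of every $m$-th diagonal matrix unit. Summing over $s$ finishes the proof. ∎

**Lemma 3.4 (large mass).** *For $0<\kappa\le1$ there is a constant $K(\kappa)$, depending only on $\kappa$, with the following property. If $x\in pMp$ is a trace-zero contraction and $\tau((\operatorname{Re}x)^2)\ge\kappa\tau(p)$, then $x$ has a $K(\kappa)$-representation.*

*Proof.* Put $y=\operatorname{Re}x$ and $c=\kappa/8$. Then $\tau(y_+)=\tau(y_-)\ge4c\,\tau(p)$. Choose a self-adjoint contraction $y'\in pMp$ of finite spectrum with $\|y-y'\|\le c$ and $\|y_\pm-y'_\pm\|\le c$. The spectral projections $e_\pm$ of $\pm y'$ for $[2c,1]$ satisfy
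$$\hat e_\pm\ge c\hat p,\qquad \pm e_\pm ye_\pm\ge ce_\pm .$$
With $n=\lceil1/c\rceil$, write $pMp=M_n(E)$ so that $e_{11}\le e_+$ and $e_{22}\le e_-$. Then $\operatorname{Re}x_{11}\ge c$ and $\operatorname{Re}x_{22}\le-c$.

Conjugation by $\operatorname{diag}(1,u,1,\dots,1)$, with $u\in E$ unitary, preserves these inequalities. It replaces $\operatorname{Re}(x_{21}-x_{12})$ by $\operatorname{Re}((x_{21}^*-x_{12})u)$. Approximating $x_{21}^*-x_{12}$ by an invertible element and using its polar decomposition, we arrange that $\operatorname{Re}(x_{21}-x_{12})\ge-c$.

Now conjugate the first two coordinates by $\frac1{\sqrt2}\begin{pmatrix}1&1\\1&-1\end{pmatrix}$. The new $(1,2)$ entry is $\frac12(x_{11}-x_{12}+x_{21}-x_{22})$. Its real part is at least $c/2$, so it has an inverse of norm at most $2/c$. After a diagonal similarity we may assume $x_{12}=1$.

Next we make two similarities of the form $x\mapsto(1-N)x(1+N)$ with $N^2=0$. The choice $N=\sum_{j\ge3}(1-x_{1j})e_{2j}$ makes $x_{1j}=1$ for all $j\ge2$. The choice $N=\sum_{j\ge2}z_je_{j1}$ then subtracts $z_j$ from $x_{jj}$ for $j\ge2$, and adds $\sum_jz_j$ to $x_{11}$. We can therefore make the diagonal equal to
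$$(\operatorname{Re}d,\ i\operatorname{Im}d,\ 0,\dots,0),\qquad d=\sum_jx_{jj}.$$
The element $d$ is trace-zero. All the similarities and their inverses are bounded in terms of $\kappa$. Lemmas 3.3 and 3.2 finish the proof. ∎

**Lemma 3.5 (small mass).** *Let $k\ge2$ be an integer and $\kappa=1/(10k^3)$. Let $x\in pMp$ be a trace-zero contraction with $\tau((\operatorname{Re}x)^2)\le\kappa\tau(p)$ and $\tau((\operatorname{Im}x)^2)\le\kappa\tau(p)$. Then there is a partition $p=q_1+\dots+q_k$ with*
$$\hat q_i=\hat p/k,\qquad\tau(q_ix)=0,\qquad\|q_ixq_i\|\le3/k .$$

*Proof.* The element $b=x^*x+xx^*$ has $\hat b\le4\kappa\hat p$. Approximate it within $\kappa$ by a positive element of $pMp$ with finite spectrum. Let $e$ be the spectral projection of the approximant for $(1/(2k^2),\infty)$. Then $\hat e\le\hat p/k$ and $\|(p-e)b(p-e)\|\le1/k^2$.

Enlarge $e$ so that $\hat e=\hat p/k$. Both $x(p-e)$ and $(p-e)x$ have norm at most $1/k$, so $\|x-exe\|\le2/k$.

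Write $pMp=M_k\otimes E$ with $e=e_{11}\otimes1$. Let $f_i\in M_k$, for $i\in\mathbb Z/k$, be the projections onto the Fourier basis. By Lemma 2.2(a) there is a partition $1_E=\sum_{l\in\mathbb Z/k}g_l$ with $\tau(g_lz)=\tau(z)/k$ for every matrix entry $z$ of $x$. Put $q_i=\sum_lf_{i+l}\otimes g_l$. Then $\hat q_i=\hat p/k$ and
$$\tau(q_ix)=\frac1k\sum_l\tau((f_{i+l}\otimes1)x)=\frac{\tau(x)}k=0 .$$
Finally, $q_ieq_i=q_i/k$ gives $\|q_iexeq_i\|\le1/k$. ∎

*Proof of Theorem 3.1.* Put
$$n=40,\qquad k=n^2-2,\qquad \kappa=1/(10k^3),\qquad K_0=10n(K(\kappa)+n^4).$$
Since $15n/k<1/2$,
$$5n\big(\max\{K(\kappa),3K_0/k\}+n^4\big)\le K_0. \tag{3.2}$$

Let $x\in pMp$ be a trace-zero contraction. Apply Lemma 2.2(c) with $y=\operatorname{Re}x$ and the constraints $\pm\operatorname{Re}x,\pm\operatorname{Im}x$. This gives $p=p_1+p''$.

Put $x''=p''xp''$. Apply the same lemma in $p''Mp''$ with $y=\operatorname{Im}x''$ and the constraints
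$$\pm\operatorname{Re}x'',\qquad\pm\operatorname{Im}x'',\qquad(\operatorname{Re}x'')^2-\kappa p'' .$$
This gives $p''=p_2+q$.

Lemma 3.4 applies to $p_1xp_1$ and to $-ip_2xp_2$. Lemma 3.5 applies to $qxq$, because $(qhq)^2\le qh^2q$ for self-adjoint $h$. We obtain
$$p=p_1+p_2+q_1+\dots+q_k, \tag{3.3}$$
where $p_1xp_1$ and $p_2xp_2$ have $K(\kappa)$-representations, each $\frac k3q_ixq_i$ is a trace-zero contraction, and $\hat q_i\le\hat p/k$.

First ignore cyclicity. We show by induction on $m$ that every trace-zero contraction in every corner is within $(3/k)^m$ of a commutator $[B,C]$ in that corner, with $\|B\|\le1$ and $\|C\|\le K_0$. The case $m=0$ is trivial. For the inductive step, replace the blocks $q_ixq_i$ in (3.3) by their approximants, and use Lemma 3.2 and (3.2). Saturation now gives an exact commutator with the same bounds.

This proves the theorem when $\hat p\le r$, where cyclicity is automatic. If the theorem holds whenever $\hat p\le rk^m$, then (3.3), Lemma 3.2 and (3.2) prove it whenever $\hat p\le rk^{m+1}$. ∎

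## 4. Commutators up to an error of small rank

For $x\in A$ put $\operatorname{rk}x=\sup_\tau d_\tau(x^*x)$. Then $\operatorname{rk}(x+y)\le\operatorname{rk}x+\operatorname{rk}y$ and $\operatorname{rk}(xy)\le\min(\operatorname{rk}x,\operatorname{rk}y)$. Consider the algebraic ideals
$$\mathcal R=\{(x_n):\lim_\omega\operatorname{rk}x_n=0\},\qquad\mathcal N=\{(x_n):\lim_\omega\|x_n\|=0\}$$
of $\ell^\infty(A)$. We have $J=\mathcal R+\mathcal N$. Indeed, if $x=u|x|\in A$ and $\|x\|_2=\delta$, then $u(|x|-\sqrt\delta)_+\in A$ has rank at most $\delta$ and is within $\sqrt\delta$ of $x$.

**Proposition 4.1.** *Let $Q,x\in\ell^\infty(A)$ with $Q^2-Q\in\mathcal R$, and suppose that $QxQ$ is trace-zero in $M$. For every $0<r\le1$ there are $B,C\in Q\ell^\infty(A)Q$ with*
$$\lim_\omega\operatorname{rk}\big(Q_nx_nQ_n-[B_n,C_n]\big)\le r .$$
*The norms of $B$ and $C$ are bounded in terms of $\|Q\|$ and $\|x\|$ alone.*

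*Proof.* The image $\bar Q\in M$ is an idempotent. Let $p$ be its range projection. Then $S=1+\bar Q-p$ has inverse $1-\bar Q+p$, and $S\bar QS^{-1}=p$.

Apply Theorem 3.1 in $pMp$, conjugate back, and lift. We obtain $B,C\in Q\ell^\infty(A)Q$ with the required norm bounds, $W\in\ell^\infty(A)Q$, and finitely many $R_j\in\ell^\infty(A)$, such that
$$QxQ-[B,C]\in J,\qquad\sum_jR_jWB^j-Q\in J .$$

We may also assume that $\lim_\omega\operatorname{rk}W_n\le r$. To see this, lift the projection $v$ of (3.1) to positive contractions $v_n$, and multiply $W_n$ on the left by $(2v_n-1)_+$. This sequence also lifts $v$. Its rank is at most $\sup_\tau\tau(\min(2v_n,1))$, whose limit is at most $r$.

Write $\equiv$ for congruence modulo $\mathcal R$. Changing a sequence on a set of indices not in $\omega$ does not affect its class. We have $\sum_jR_jWB^j\equiv Q+F$ with $F\in\mathcal N$, and we may assume $\|F\|\le1/2$. Multiplying on the right by $Q$ gives $\sum_jR_jWB^j\equiv(1+F)Q$. After absorbing $(1+F)^{-1}$ into the $R_j$,
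$$\sum_jR_jWB^j\equiv Q .$$

Choose $E\in\mathcal N$ with $QxQ-[B,C]\equiv E$. Put $H_j=QER_jW\in Q\mathcal NQ$. Then
$$QxQ-[B,C]\equiv QEQ\equiv\sum_jH_jB^j .$$
The element $C_0=-\sum_j\sum_{i=0}^{j-1}B^iH_jB^{j-1-i}$ lies in $Q\mathcal NQ$ and satisfies $[B,C_0]=\sum_j(H_jB^j-B^jH_j)$. Therefore
$$QxQ-[B,C+C_0]\equiv\Big(\sum_jB^jQER_j\Big)W .$$
The right side has limiting rank at most $r$. Since $C_0\in\mathcal N$, we may assume $\|C_0\|\le1$. Replace $C$ by $C+C_0$. ∎

## 5. An exact local normal form

From now on $a\in A$ is trace-zero with $\|a\|=1$, and all constants implicit in $O(\cdot)$ are absolute. Theorem A holds for $a$ if and only if it holds for $a^*$.

**Proposition 5.1.** *After replacing $a$ by $a^*$ if necessary, there are a nonzero hereditary subalgebra $D\subseteq A$, a scalar $s$, and elements $V_i,L_i\in A$ for $i=1,2,3$, with $|s|,\|V_i\|,\|L_i\|=O(1)$, such that*
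$$L_iV_jd=\delta_{ij}d,\qquad L_iaV_id=0\qquad(d\in D), \tag{5.1}$$
$$aV_2=V_1+V_3,\qquad L_1a=L_2+sL_3. \tag{5.2}$$

*Proof.* **Choice of vectors.** For a state $\varphi$, put $\operatorname{var}_\varphi(x)=\min_{\lambda\in\mathbb C}\varphi(|x-\lambda|^2)$. One of $\operatorname{Re}a$ and $\operatorname{Im}a$ has norm at least $1/2$. Being trace-zero, it has spectrum of diameter at least $1/2$. So it has variance at least $1/16$ in some state $\varphi$. Since
$$\operatorname{var}_\varphi(a)+\operatorname{var}_\varphi(a^*)=2\operatorname{var}_\varphi(\operatorname{Re}a)+2\operatorname{var}_\varphi(\operatorname{Im}a),$$
we may assume $\operatorname{var}_\varphi(a)\ge1/16$. Averaging $\varphi$ with a tracial state gives a faithful state $\psi$ with $\operatorname{var}_\psi(a)\ge1/32$.

Represent $A$ irreducibly. The image contains no nonzero compact operator. By Glimm's lemma [BO, §1.4], $\psi$ is the limit of the vector states of a weakly null sequence of unit vectors.

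Put $F=\operatorname{span}\{1,a,a^2\}$. Let $\xi$ be a late term of this sequence. Let $\xi'$ be the normalized projection of a much later term onto $(F^*F\xi)^\perp$. Then:

* $F\xi\perp F\xi'$;
* the maps $x\mapsto x\xi$ and $x\mapsto x\xi'$ are injective on $F$;
* $\operatorname{dist}(a\xi,\mathbb C\xi)\ge1/6$ and $\operatorname{dist}(a\xi',\mathbb C\xi')\ge1/6$.

Choose $\eta\in F\xi$ with $\langle\xi,\eta\rangle=0$, $\langle a\xi,\eta\rangle=1$ and $\|\eta\|\le6$. Put $s=\langle a^2\xi,\eta\rangle$. Choose $\eta'\in F\xi'$ with $\langle\xi',\eta'\rangle=1$, $\langle a\xi',\eta'\rangle=-s$ and $\|\eta'\|\le43$. By Kadison's transitivity theorem there is a unitary $v\in A$ with $v\xi=\xi'$.

**Exact excision.** The map $x\mapsto x\xi$ is injective on $E=F+Fv$. Choose a basis $x_1,\dots,x_m$ of $E$ for which the vectors $x_i\xi$ are orthonormal. Excision of the pure state defined by $\xi$ [AAP, Proposition 2.2] gives a positive $g$ of norm one with
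$$\|g(x_i^*x_j-\delta_{ij})g\|<\frac1{2m}\quad\text{for all }i,j .$$
After a small perturbation of $g$ by functional calculus, the hereditary subalgebra $D=\{d:gd=dg=d\}$ is nonzero.

Let $R$ be the row $(x_1g,\dots,x_mg)$, and put $\Gamma=R^*R+(1-g^2)1_m$. Then $\|\Gamma-1\|<1/2$, so the column $R'=\Gamma^{-1}R^*$ has norm at most $3$. For $d\in D$, let $d^{(j)}$ be the column with $d$ in position $j$ and zeros elsewhere. Then
$$R'x_jd=\Gamma^{-1}R^*R\,d^{(j)}=d^{(j)} .$$
Hence $\ell=\sum_i\langle x_i\xi,\eta\rangle R'_i$ has norm at most $3\|\eta\|$, and
$$\ell xd=\langle x\xi,\eta\rangle d\qquad(x\in E,\ d\in D).$$
Define $\ell'$ from $\eta'$ in the same way. Acting on $D$ from the left, the products $\ell x$ and $\ell'x$ are the following scalars:
$$\begin{array}{c|ccccc}x&1&a&a^2&v&av\\\hline \ell x&0&1&s&0&0\\ \ell'x&0&0&0&1&-s\end{array}$$

**The normal form.** Set
$$\begin{aligned}V_1&=a-s+v,& V_2&=1,& V_3&=s-v,\\ L_1&=\ell,& L_2&=\ell a-s\ell+s\ell',& L_3&=\ell-\ell' .\end{aligned}$$
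The identities (5.2) hold by definition. The table gives $L_iV_jd=\delta_{ij}d$ and $L_3aV_3d=(s-s)d=0$. The identities $L_1aV_1d=L_2aV_2d=0$ then follow from (5.2). ∎

For $d\in D$ put $\Phi_i(d)=V_idL_i$ and $\Phi=\Phi_1+\Phi_2+\Phi_3$. By (5.1), for $d,d'\in D$ and $\tau\in T(A)$,
$$\Phi_j(d')V_id=\delta_{ij}V_id'd,\qquad L_i\Phi_j(d)=\delta_{ij}dL_i,\qquad\tau(\Phi(d)a)=0. \tag{5.3}$$
In particular, the $\Phi_i$ are homomorphisms of norm $O(1)$ whose ranges annihilate one another. They need not preserve adjoints.

## 6. Proof of Theorem A

### Step 1. Cutoffs and an error of small rank

Fix $0\ne b\in D_+$ and $r>0$ with $21r<\inf_\tau d_\tau(b)$. By (A2) there is a positive $c$ with $d_\tau(c)=3r$ for all $\tau$. Then $1_7\otimes c\precsim b$. By (A3) we may regard $M_7(\operatorname{her}(c))$ as a hereditary subalgebra of $D$, with traces preserved. We identify $\operatorname{her}(c)$ with its upper left corner.

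For $\alpha<\beta$, let $\chi_{\alpha,\beta}$ be the continuous function that is $0$ up to $\alpha$, is $1$ from $\beta$ on, and is linear in between. For $n\in\mathbb N$ define
$$b_j=\chi_{j/6,(j+1)/6}(c_{1/n})\quad(1\le j\le4),$$
$$t'=1_7\otimes b_1,\qquad t=1_7\otimes b_2,\qquad h=\chi_{1/3,1/2}(t),$$
$$Q=1-\Phi(t'),\qquad P=1-\Phi(h).$$
Thus $b_jb_{j+1}=b_{j+1}$ and $t't=t$. By (5.3), $\tau(PaP)=\tau(P^2a)=\tau(a)=0$, and likewise $\tau(QaQ)=0$.

By (2.1), $\tau(b_4)\to3r$ uniformly as $n\to\infty$. Also, $\operatorname{rk}f(c_{1/n})\to0$ for every continuous $f$ vanishing near $0$ and $1$. So, as sequences in $n$, both $Q^2-Q$ and $P-Q$ lie in $\mathcal R$.

Apply Proposition 4.1 and fix a suitable $n$. We get $B,C\in QAQ$ of norm $O(1)$ such that the trace-zero element
$$e=PaP-[B,C]$$
satisfies $\operatorname{rk}e<2r<d_\tau(b_4)$ for all $\tau$.

For $\sigma\in\{0,\frac12\}$ put
$$D_\sigma=\operatorname{her}((t-\sigma)_+),\qquad g_\sigma=\chi_{\sigma+1/4,\,\sigma+1/3}(t)\in D_\sigma .$$
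The element $t'$ acts as a unit on $D_0$, and $h$ acts as a unit on $D_{1/2}$. So (5.3) gives
$$QV_iD_0=0=D_0L_iQ,\qquad PV_iD_{1/2}=0=D_{1/2}L_iP. \tag{6.1}$$

### Step 2. Factoring the error

By strict comparison and (A3), $|e|=Y^*Y$ with $YY^*\in\operatorname{her}(b_4)$. Let $e=u|e|$ be the polar decomposition in $A^{**}$, and put $X=uY^*$. Then
$$e=XY,\qquad X\in\overline{eA}\cap\overline{Ab_4},\qquad Y\in\overline{Ae}\cap\overline{b_4A},\qquad\|X\|,\|Y\|=O(1).$$
Consequently, by (6.1),
$$Xg_{1/2}=X,\qquad g_{1/2}Y=Y,\qquad D_{1/2}L_iX=0=YV_iD_{1/2}. \tag{6.2}$$

The reversed product $YX$ lies in $\operatorname{her}(b_4)$ and is trace-zero. By (A4), $YX=\sum_{j=1}^7[x_j,y_j]$ with $x_j,y_j\in\operatorname{her}(b_4)$ of norm $O(1)$. In $M_7(\operatorname{her}(c))$ put
$$\beta_1=\operatorname{diag}(x_j),\qquad\gamma_1=\operatorname{diag}(y_j),$$
$$\beta_2=\sum_{j=1}^6e_{j,j+1}\otimes b_3,\qquad\gamma_2=\sum_{j=1}^6e_{j+1,j}\otimes\sum_{i>j}[x_i,y_i].$$
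With $z_i=[\beta_i,\gamma_i]$, a telescoping computation gives
$$YX=z_1+z_2. \tag{6.3}$$
The element $t$, and hence $g_{1/2}$, acts as a unit on $\beta_i$, $\gamma_i$ and $z_i$. In particular these elements lie in $D_{1/2}$.

### Step 3. A Sylvester equation without projections

Let $\zeta_1,\zeta_2,\zeta_3$ be the cube roots of unity, and put
$$\Delta=\sum_{i=1}^3\zeta_i\Phi_i(t).$$
Call $w\in A$ *separated* if it has one of the following forms, for some $i$, some $\sigma\in\{0,\frac12\}$ and some $y$ of norm $O(1)$:

* $w=V_iy$, where $g_\sigma y=y$ and $yV_iD_\sigma=0$;
* $w=yL_i$, where $yg_\sigma=y$ and $D_\sigma L_iy=0$.

**Lemma 6.1.** *Suppose that $B'$ commutes with $\Delta$ and $\|B'\|\le1/16$. Then every separated $w$ equals $[\Delta+B',Z]$ for some $Z\in A$ of norm $O(1)$.*

*Proof.* For $\lambda\in\mathbb C$ we have
$$\exp(\lambda\Delta)=1+\sum_j\Phi_j(\exp(\lambda\zeta_jt)-1).$$
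Let $w=V_iy$ be of the first form. Put $\theta=\bar\zeta_i$ and let $\rho\ge0$. By (5.3),
$$\|\exp(-\rho\theta\Delta)V_ig_\sigma\|=\|V_i\exp(-\rho t)g_\sigma\|=O\big(\exp(-\rho(\sigma+\tfrac14))\big).$$
In the expansion of $y\exp(\rho\theta\Delta)$, the terms with $j\ne i$ are $O(1)$, because $\operatorname{Re}(\bar\zeta_i\zeta_j)<0$. Since $yV_iD_\sigma=0$, the term with $j=i$ equals $y\Phi_i(\exp(\rho\min(t,\sigma))-1)$, which is $O(\exp(\rho\sigma))$. Hence
$$\|\exp(-\rho\theta\Delta)\,w\exp(\rho\theta\Delta)\|=O(\exp(-\rho/4)).$$
For $w$ of the second form, the symmetric argument gives the same estimate with $\theta=-\bar\zeta_i$.

Put $U=\Delta+B'$. Since $B'$ commutes with $\Delta$, the integrand in
$$Z=\theta\int_0^\infty\exp(-\rho\theta U)\,w\exp(\rho\theta U)\,d\rho$$
is $O(\exp(-\rho/8))$. Its derivative in $\rho$ is obtained by applying $-\theta[U,\cdot\,]$ to it. Therefore $[U,Z]=w$. ∎

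Write $x\approx x'$ if $x-x'$ is a sum of $O(1)$ separated elements. We have
$$a-PaP=\Phi(h)a+Pa\Phi(h)=\sum_iV_i(hL_ia)+\sum_i(PaV_ih)L_i .$$
These six terms are separated with $\sigma=0$. Indeed $g_0h=h$, and for $d\in D_0$ the relations (5.1) and (5.3) give
$$hL_iaV_id=0,\qquad dL_iPaV_ih=d(1-h)L_iaV_ih=0 .$$
Thus
$$a\approx[B,C]+XY. \tag{6.4}$$

### Step 4. Two similarities

All separated elements in this step have $\sigma=\frac12$. Put
$$N_1=V_2Y,\qquad\tilde X=X-V_2z_2,\qquad N_2=\tilde XL_1 .$$
By (5.1) and (6.2),
$$YV_iY=0,\qquad L_iV_jY=\delta_{ij}Y,\qquad\tilde Xg_{1/2}=\tilde X,\qquad D_{1/2}L_1\tilde X=0 .$$
Hence $N_1^2=N_2^2=0$.

Let $a'=(1-N_1)a(1+N_1)$. Since $aV_2=V_1+V_3$, the quadratic term vanishes, and
$$a'=a+V_1Y+V_3Y-V_2Ya .$$
The terms $V_1Y$ and $V_3Y$ are separated by (6.2). So is $V_2Ya$, because $YaV_2D_{1/2}=Y(V_1+V_3)D_{1/2}=0$. Therefore
$$a'\approx a,\qquad L_1a'=L_2+sL_3+Y. \tag{6.5}$$

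Let $a''=(1-N_2)a'(1+N_2)$. Then
$$a''=a'-\tilde XL_1a'+yL_1,\qquad\text{where }y=(1-N_2)a'\tilde X .$$
By (6.5),
$$-\tilde XL_1a'=-XY+\Phi_2(z_2)-XL_2-sXL_3+V_2z_2(sL_3+Y).$$
The last three terms are separated, by (6.2) and (5.1). So
$$-\tilde XL_1a'\approx-XY+\Phi_2(z_2). \tag{6.6}$$

For $d\in D_{1/2}$ we have $dL_1N_2=0$. Using (6.5), (6.2), (5.1) and (6.3),
$$dL_1y=d(L_2+sL_3+Y)(X-V_2z_2)=d(YX-z_2)=dz_1 .$$
Thus $y'=y-V_1z_1$ satisfies $D_{1/2}L_1y'=0$ and $y'g_{1/2}=y'$. This means that $y'L_1$ is separated, so
$$yL_1\approx\Phi_1(z_1). \tag{6.7}$$

When we combine (6.4)–(6.7), the error $XY$ cancels:
$$a''\approx[B,C]+\Phi_1(z_1)+\Phi_2(z_2). \tag{6.8}$$

### Step 5. Conclusion

Put
$$B'=B+\Phi_1(\beta_1)+\Phi_2(\beta_2),\qquad C'=C+\Phi_1(\gamma_1)+\Phi_2(\gamma_2).$$
By (6.1), $B$ and $C$ annihilate every $\Phi_i(D_0)$ on both sides. Hence the right side of (6.8) is $[B',C']$. Since $t$ acts as a unit on $\beta_i$ and $\gamma_i$, both $B'$ and $C'$ commute with $\Delta$.

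Rescale $B'$ and $C'$ by reciprocal absolute constants so that $\|B'\|\le1/16$. Lemma 6.1 gives $Z$ of norm $O(1)$ with $a''-[B',C']=[\Delta+B',Z]$. Since $[\Delta,C']=0$,
$$a''=[\Delta+B',\ C'+Z].$$
Finally, $a=Sa''S^{-1}$ with $S=(1+N_1)(1+N_2)$, and $\|S^{\pm1}\|=O(1)$. Therefore
$$a=\big[\,S(\Delta+B')S^{-1},\ S(C'+Z)S^{-1}\,\big],$$
and both factors have norm $O(1)$. This proves Theorem A. ∎
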